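# The optimal rate in Kac's program for the Boltzmann equation with soft potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the empirical measure of Kac's particle system converges to the solution of the homogeneous non-cutoff Boltzmann equation at the optimal rate $N^{-1/2}$ in $H^{-3}(\mathbb R^3)$. The rate holds in mean square for $\gamma\in(-2,0)$ and in probability for $\gamma\in(-3,-2]$. Previously a non-optimal rate was known for $\gamma\in(-1,0)$, and no rate for $\gamma\le-1$. The proof applies the perturbation method of Hutzenthaler and Jentzen to a new one-sided Lipschitz estimate, which compares an $L^3$ density with an arbitrary probability measure.

## 1. Introduction

### 1.1 Setting

Two velocities $v,w\in\mathbb R^3$ collide into
$$v'=\tfrac{v+w}2+\tfrac{|v-w|}2\sigma,\qquad w'=\tfrac{v+w}2-\tfrac{|v-w|}2\sigma,\qquad \sigma\in\mathbb S^2 .$$
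Let $\theta$ be the angle between $\sigma$ and $v-w$, and let $\mathrm{Av}_\theta$ denote the mean over all $\sigma$ with this angle. The collision kernel is $|v-w|^\gamma b(\cos\theta)$ with $\gamma\in(-3,0)$. By the usual symmetrisation we take $\theta\le\pi/2$. Put $\beta(d\theta)=2\pi b(\cos\theta)\sin\theta\,d\theta$. We always assume
$$\int\theta^p\,\beta(d\theta)<\infty\quad\text{for some }p\in[\tfrac32,2]\text{ with }p<\tfrac32+|\gamma|. \tag{A}$$
Inverse power laws have $\beta(d\theta)\asymp\theta^{-1-\nu}d\theta$ with $\nu=(1-\gamma)/2$. They satisfy (A), with $p=2$ if $\gamma<-\frac12$ and $p=\frac32$ otherwise.

For $\varphi\in C^2(\mathbb R^3)$ and permutation-symmetric $G\in C^2(\mathbb R^{3N})$, set
$$A\varphi(v,w)=\tfrac12|v-w|^\gamma\int \mathrm{Av}_\theta[\varphi(v')+\varphi(w')-\varphi(v)-\varphi(w)]\,\beta(d\theta),$$
$$\mathcal LG(V)=\frac1N\sum_{i<j}|V_i-V_j|^\gamma\int \mathrm{Av}_\theta[G(V^{ij})-G(V)]\,\beta(d\theta).$$
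Here $V^{ij}$ is $V$ after a collision of particles $i$ and $j$, and pairs of equal velocities contribute zero. The integrals converge because, for even $\psi\in C^2(\mathbb R^3)$, Taylor's formula gives
$$|\mathrm{Av}_\theta\,\psi(|y|\sigma)-\psi(y)|\le C\theta^2|y|^2\sup_{|z|\le|y|}|\nabla^2\psi(z)|,\qquad y=v-w. \tag{1}$$

Write $\langle v\rangle=(1+|v|^2)^{1/2}$. A *weak solution* on $[0,T]$ is a weakly continuous family of probability measures $f_t$ with bounded third moments such that
$$\langle f_t,\varphi\rangle=\langle f_0,\varphi\rangle+\int_0^t\langle f_s\otimes f_s,A\varphi\rangle\,ds\qquad\text{whenever }\varphi\in C^2,\ |\nabla^2\varphi|\le C\langle v\rangle .$$
For $\gamma\le-2$ we only consider bounded densities, so these integrals always converge. We normalise solutions to have mean zero.

A *Kac process* is a càdlàg process $V(t)\in\mathbb R^{3N}$ that conserves momentum and energy, and for which $G(V(t))-\int_0^t\mathcal LG(V(s))\,ds$ is a local martingale for every symmetric $G\in C^2$. Its empirical measure is $\mu^N_t=N^{-1}\sum_i\delta_{V_i(t)}$. The Fisher information of a density $F$ is $I(F)=\int|\nabla F|^2/F$.

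### 1.2 Previous results

Kac's program [Ka] asks for a derivation of the Boltzmann equation from this process. Rates are known for Maxwell molecules, hard spheres and hard potentials [MM, No, CF, He]. For soft potentials the best results known to us are the following.

* Fournier and Mischler [FM] proved convergence, without a rate, for $\gamma\in(-2,0)$.
* Tabary [Ta] proved convergence, without a rate, for $\gamma\in(-3,-2]$.
* Liu, Xu and Zhang [LXZ] obtained the first rate, for $\gamma\in(-1,0)$. They assume $I(f_0)<\infty$ and a moment of order $q>8/(1+\gamma)$, and prove
$$\sup_{t\le T}\mathbb E\,W_2^2(\mu^N_t,f_t)\le C\big(N^{-1/3}+N^{-\ell(q,\gamma)}\big),$$
where $\ell(q,\gamma)\to 2(1+\gamma)/(5+2\gamma)$ as $q\to\infty$. For a smooth observable this gives at best $N^{-1/6}$. They note that their method does not reach $\gamma\le-1$.

All three works use the monotonicity of the Fisher information proved by Imbert, Silvestre and Villani [ISV]. For the analogous problem for the Landau equation, see [FH, FW, L1] and the preprint [L2], whose text we could not consult.

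### 1.3 New results

For a signed measure $\eta$, let
$$\|\eta\|^2=(2\pi)^{-3}\int|\hat\eta(\xi)|^2|\xi|^{-6}d\xi .$$
This homogeneous norm dominates the $H^{-3}$ norm. Let $\Gamma(x)=|x|^3/(96\pi)$, so that $-\Delta^3\Gamma=\delta_0$. For probability measures $\mu,f$ with finite third moments and equal means, put
$$\mathcal Q(\mu,f)=\langle\mu\otimes\mu-f\otimes f,\;A\varphi\rangle,\qquad\varphi=\Gamma*(\mu-f).$$
This is the weak form of the scalar product of $\mu-f$ with the difference of the two collision operators.

**Theorem 1 (stability).** *Let $\gamma\in(-2,0)$. There is $C=C(\gamma,\beta)$ such that, for all such $\mu,f$ with $f\in L^3$,*
$$\mathcal Q(\mu,f)\le C\|f\|_{L^3}^{|\gamma|/2}\|\mu-f\|^2. \tag{2}$$
*Consequently, any two weak solutions satisfy*
$$\|g_t-f_t\|\le\exp\Big(C\int_0^t\|f_s\|_{L^3}^{|\gamma|/2}ds\Big)\|g_0-f_0\|$$
*whenever the integral is finite.*

No regularity of $\mu$ or $g$ is required. The Wasserstein stability estimates for soft potentials need either integrability of both solutions [FG] or $\gamma>-1$ [Xu].

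**Theorem 2 (moderately soft potentials).** *Let $\gamma\in(-2,0)$, and let $f$ be a weak solution with $\int_0^T\|f_t\|_{L^3}^{|\gamma|/2}dt<\infty$. There is $C$ such that, for every $N\ge2$ and every Kac process with initial law $f_0^{\otimes N}$,*
$$\sup_{t\le T}\mathbb E\|\mu^N_t-f_t\|_{H^{-3}}^2\le\frac CN,\qquad \mathbb E\sup_{t\le T}\|\mu^N_t-f_t\|_{H^{-3}}\le\frac C{\sqrt N}.$$

**Theorem 3 (very soft potentials).** *Let $\gamma\in(-3,-2]$, and suppose $\beta(d\theta)\ge c\,\theta^{-1-\nu}d\theta$ near $0$ for some $c>0$ and $\nu\in(1,2)$. Let $f$ be a weak solution such that $f_0$ has a finite fourth moment and*
$$\|\langle v\rangle^2f_t\|_{L^\infty}+I(f_t)+\langle f_t,|v|^3\rangle\le K\qquad(t\le T). \tag{3}$$
*Consider a Kac process with initial law $f_0^{\otimes N}$ whose laws $F_t$ satisfy $I(F_t)\le KN$ for $t\le T$. Put $\kappa=2(3+\gamma)/9$. Then*
$$\sup_{t\le T}\mathbb E\min\big\{N\|\mu^N_t-f_t\|_{H^{-3}}^2,\;N^\kappa\big\}\le C(\gamma,\beta,K,T).$$
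*In particular, for $t\le T$ and $a>0$,*
$$\mathbb P\big(\|\mu^N_t-f_t\|_{H^{-3}}>aN^{-1/2}\big)\le C(a^{-2}+N^{-\kappa}),\qquad \mathbb E\|\mu_t^N-f_t\|^2_{H^{-3}}\le CN^{-\kappa}.$$

The order $N^{-1/2}$ cannot be improved, by the central limit theorem at $t=0$. For $\gamma\le-2$ we obtain this order only in probability, and our mean-square rate is not claimed to be sharp. All estimates are on finite time intervals.

**The hypotheses hold in the physical cases.** The following known results show this. They are not used in the proofs.

* By [ISV], $I(f_t)$ is nonincreasing if $|\gamma|\le2\sqrt{\Lambda_b}$, where $\Lambda_b\ge1$ is the constant in their inequality on the sphere. This condition is automatic for $|\gamma|\le2$. For inverse power laws with $\gamma<-2$, it is verified in [ISV] by a numerical comparison of kernels.
* For these non-cutoff kernels, bounded rapidly decaying data generate global smooth rapidly decaying solutions [ISV].
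* Kac processes with $I(F_t)\le I(F_0)=NI(f_0)$ are constructed in [FM, Theorem 4.1] for moderately soft potentials and in [Ta, Proposition 4.11] for very soft potentials.

Since $\|f\|_{L^3}\le CI(f)$, Theorem 2 covers the solutions with finite Fisher information considered in [FM, LXZ], as soon as $f_0$ has a third moment. Theorem 3 covers Schwartz data for the remaining inverse power laws.

### 1.4 Method

Hutzenthaler and Jentzen [HJ] compare a solution $X$ of an equation with drift $\mathsf b$ in a Hilbert space to an arbitrary Itô process $Y$. They divide $\|X-Y\|^2$ by an exponential integrating factor built from the quotient
$$\frac{\langle X_t-Y_t,\mathsf b(X_t)-\mathsf b(Y_t)\rangle}{\|X_t-Y_t\|^2}.$$
Only the local errors remain. The drift need not be globally monotone, because the quotient matters only along the two processes.

We take $X=f$ and $Y=\mu^N$. In the norm $\|\cdot\|$, the local error produced by the jumps is $O(1/N)$. The main task is to bound the quotient although $\mu^N$ is atomic and the kernel is singular. This is possible because $\mu^N$ is positive: a cluster of particles can be cancelled in $\mu^N-f$ only by mass of $f$, and that mass is spread out.

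Fourier norms for Maxwell molecules appear in [TV, MM]. Comparing atoms with a density through a quadratic energy is in the spirit of the modulated energy method [Se]. The use of Fisher information for singular particle systems, needed here only in Section 6, goes back to [FHM].

We write $\lesssim$ for inequality up to a constant depending on $\gamma$ and $\beta$, on the initial moments in Section 5, and on $K$ in Section 6.

## 2. The potential of $\mu-f$

Fix probability measures $\mu,f$ with finite third moments and equal means, with $f\in L^3$. Write
$$\eta=\mu-f,\quad\bar\mu=\mu+f,\quad\varepsilon=\|\eta\|,\quad\varphi=\Gamma*\eta,\quad H=\nabla^2\varphi,\quad U=\nabla^3\varphi,$$
and
$$(u,w)=\int\nabla^3u:\nabla^3w\,dy .$$

Since $\nabla^3\Gamma$ is bounded, $\varphi\in C^{2,1}$ and $|U|\lesssim1$. The measure $\eta$ annihilates affine functions. Subtracting the first-order Taylor polynomial of $w\mapsto\nabla^n\Gamma(x-w)$ therefore gives $|\nabla^n\varphi(x)|\le C_\eta\langle x\rangle^{1-n}$ for $0\le n\le3$. In particular $H$ is bounded and vanishes at infinity. From $-\Delta^3\varphi=\eta$, Plancherel's theorem and Sobolev's inequality,
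$$\langle\eta,g\rangle=(g,\varphi)\quad(g\in H^3(\mathbb R^3)),\qquad \varepsilon^2=\|U\|_{L^2}^2=\langle\eta,\varphi\rangle,\qquad\|H\|_{L^6}\lesssim\varepsilon . \tag{4}$$
The identity $\|U\|_{L^2}^2=\langle\eta,\varphi\rangle$ follows by taking for $g$ a cutoff of $\varphi$ at a radius tending to infinity.

Define
$$a_r(x)=\Big(r^{-3}\int_{B(x,r)}|U|^2\Big)^{1/2}.$$
Then $a_r\le r^{-3/2}\varepsilon$ and $\|a_r\|_{L^2(dx)}\lesssim\varepsilon$. For $g\in H^3$ supported in the unit ball $B_1$, (4) gives
$$\big\langle\eta,g(\tfrac{\cdot-x}r)\big\rangle=\int\nabla^3g(y):U(x+ry)\,dy,\qquad \big|\big\langle\eta,g(\tfrac{\cdot-x}r)\big\rangle\big|\le\|\nabla^3g\|_{L^2}\,a_r(x). \tag{5}$$

Fix a smooth radial probability density $\varrho$ supported in $B_1$, and put $H_r(x)=\int H(x+ry)\varrho(y)\,dy$. Differentiation and Hölder's inequality give
$$|\nabla H_r|+|\partial_rH_r|\lesssim a_r,\qquad|\nabla^nH_r|\lesssim r^{-n-1/2}\varepsilon\quad(0\le n\le3). \tag{6}$$

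**Lemma 4.** *For all $x$ and $R>0$,*
$$\bar\mu(B(x,R))+\|U\|_{L^\infty(B(x,R))}\lesssim a_{4R}(x)+f(B(x,4R)).$$

*Proof.* Apply (5) at radius $4R$ to a bump function $0\le g\le1$ that equals $1$ on $B_{1/2}$. Since $\mu\ge0$, we get
$$\bar\mu(B(x,2R))\lesssim a_{4R}(x)+f(B(x,4R)).$$
Now write $U=U_1+U_2$ with $U_1=\nabla^3\Gamma*(\eta1_{B(x,2R)})$. Then $|U_1|\lesssim\bar\mu(B(x,2R))$, and $\Delta^3U_2=0$ in $B(x,2R)$. The interior elliptic estimate gives
$$\|U_2\|_{L^\infty(B(x,R))}\lesssim R^{-3/2}\|U_2\|_{L^2(B(x,2R))}\lesssim a_{4R}(x)+\bar\mu(B(x,2R)).\qquad\square$$

The next lemma says that, in the integrals we need, $\mu$ behaves as if it were as regular as $f$.

**Lemma 5.** *For every $r>0$,*
$$\int a_r^2\,d\bar\mu\lesssim\|f\|_{L^3}\,\frac{\varepsilon^2}r,\qquad\int a_r|H_r|\,d\bar\mu\lesssim\|f\|_{L^3}\,\varepsilon^2. \tag{7}$$
*If $\langle x\rangle^2f$ is bounded, then also*
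$$\int\langle x\rangle^2a_r^2\,d\bar\mu\lesssim\|\langle x\rangle^2f\|_{L^\infty}\,\varepsilon^2. \tag{8}$$

*Proof.* We use a stopping radius of Calderón–Zygmund type. Let
$$m_R(x)=\sup_{t\ge1}t^{-3}f(B(x,tR)).$$
This is nondecreasing in $R$ and satisfies $m_{cR}\le c^3m_R$ for $c\ge1$. Hence it is continuous in $R$.

Let $R(x)$ be the smallest $R\ge r$ such that $a_S(x)\le m_S(x)$ for all $S\ge R$. It is locally bounded in $x$, because $a_S\le S^{-3/2}\varepsilon$ and $m_S(x)\ge f(B(x,S))$. If $R=R(x)>r$, then $a_R(x)=m_R(x)$ by continuity. In all cases, Lemma 4 gives for $R=R(x)$
$$\bar\mu(B(x,6R))+\|U\|_{L^\infty(B(x,6R))}\lesssim m_{24R}(x)\lesssim m_R(x). \tag{9}$$

By monotone convergence it suffices to integrate over a bounded set. Vitali's lemma provides disjoint balls $B^n=B(x_n,R_n)$, with $R_n=R(x_n)$, whose fivefold dilates cover that set. Put
$$m_n=m_{R_n}(x_n),\qquad A_n=\sup\{a_s(x):x\in5B^n,\ r\le s\le R_n\}.$$
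If $R_n>r$, then (9) gives $A_n\lesssim a_{R_n}(x_n)$, so $R_n^3A_n^2\lesssim\int_{B^n}|U|^2$. If $R_n=r$, then $R_n^3A_n^2\le\int_{6B^n}|U|^2$, and the balls $6B^n$ of this kind have bounded overlap. Therefore
$$\sum_nR_n^3A_n^2\lesssim\varepsilon^2,\qquad\bar\mu(5B^n)\lesssim m_n. \tag{10}$$

Let $\mathcal M$ be the Hardy–Littlewood maximal operator. Then
$$m_n\lesssim R_n^3\inf_{B^n}\mathcal Mf\lesssim R_n^2\|\mathcal Mf\|_{L^3(B^n)}\lesssim R_n^2\|f\|_{L^3}.$$
Since $R_n\ge r$, the first bound in (7) follows from (10).

For $x\in5B^n$, use (6) to move from $(x,r)$ to $(x,R_n)$ and then to $(x_n,R_n)$. This gives
$$|H_r(x)|\lesssim R_nA_n+R_n^{-1/2}\|H\|_{L^6(B^n)}.$$
Hence
$$\int_{5B^n}a_r|H_r|\,d\bar\mu\lesssim\|\mathcal Mf\|_{L^3(B^n)}\big(R_n^3A_n^2+R_n^{3/2}A_n\|H\|_{L^6(B^n)}\big).$$
Sum over $n$, using (10), (4) and Hölder's inequality with exponents $3,2,6$. This proves the second bound in (7).

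Finally, $\int_{B(x,R)}\langle y\rangle^{-2}dy\lesssim R^3(\langle x\rangle+R)^{-2}$. Thus
$$(\langle x_n\rangle+R_n)^2m_n\lesssim\|\langle x\rangle^2f\|_{L^\infty}R_n^3,$$
and (10) gives (8). $\square$

## 3. Collisions at one scale

Let $S_\alpha u(y)$ be the mean of $u$ over the circle of points of length $|y|$ that make the angle $\alpha$ with $y$. Let $D_cu(y)=u(cy)$. When the velocities $y$ and $0$ collide with angle $\theta$, the averaged increment of $u$ is
$$C_\theta u=M_\theta u-u+M'_\theta u-u(0),$$
where
$$M_\theta=D_{\cos(\theta/2)}S_{\theta/2},\qquad M_\theta'=D_{\sin(\theta/2)}S_{(\pi-\theta)/2}.$$
For a polynomial $\Pi$ of degree at most two, a direct computation gives
$$C_\theta\Pi(y)=-\tfrac38\sin^2\theta\;\nabla^2\Pi:(y\otimes y)^\circ, \tag{11}$$
where $^\circ$ denotes the traceless part.

Write $u=\sum_lu_l$ for the decomposition by degree of spherical harmonics. It is orthogonal in every $H^n(\mathbb R^3)$ and for $(\cdot,\cdot)$. It commutes with dilations and with multiplication by radial functions. By the Funk–Hecke formula, $S_\alpha u_l=P_l(\cos\alpha)u_l$, where $P_l$ is the Legendre polynomial. In particular $S_\alpha$ is a contraction on $H^3(\mathbb R^3)$. By extension, it is bounded on $H^3(B_1)$ uniformly in $\alpha$.

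We use three elementary bounds, valid for $0\le\alpha\le\pi/4$:
$$P_l(\cos\alpha)\ge-\tfrac12,\qquad1-P_l(\cos\alpha)\lesssim l(l+1)\alpha^2,\qquad 1-P_l(\cos\alpha)\gtrsim l^2\alpha^2\ \text{ if }l\alpha\le1. \tag{12}$$
For the first, apply positive definiteness of $P_l(e\cdot e')$ to three unit vectors with mutual angles $\alpha$. The second follows from $|P_l'|\le l(l+1)/2$. The third follows from the alternating expansion $P_l(\cos\alpha)=\sum_k(-1)^k\binom lk\binom{l+k}k\sin^{2k}(\alpha/2)$.

Fix a smooth radial function $\chi$, compactly supported in $\{\frac14<|y|<1\}$ and equal to a positive constant near $\{\frac12\le|y|\le\frac34\}$. Normalise it so that
$$|y|^\gamma=\int_0^\infty r^\gamma\chi(y/r)^2\,\frac{dr}r\qquad(y\ne0). \tag{13}$$

For given $x$ and $r$, write
$$\varphi(x+ry)=\Pi_{x,r}(y)+r^3u_{x,r}(y). \tag{14}$$
Here $\Pi_{x,r}$ is the polynomial of degree at most two for which $u_{x,r}$ and its derivatives of order at most two have $\varrho$-mean zero. By Poincaré's inequality,
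$$\nabla^2\Pi_{x,r}=r^2H_r(x),\qquad\nabla^3u_{x,r}(y)=U(x+ry),\qquad\|u_{x,r}\|_{H^3(B_1)}\lesssim a_r(x). \tag{15}$$

**Lemma 6.** *Let $u=u_{x,r}$, $g=\chi u$ and*
$$\bar a_{r,\theta}(x)=\frac1r\int_{r\sin(\theta/2)}^ra_s(x)\,ds .$$
*Then*
$$(\chi^2C_\theta u,u)\le-\tfrac18\big((1-S_{\theta/2})g,g\big)+C\theta^2a_r(x)\big(a_r(x)+\bar a_{r,\theta}(x)\big).$$

*Proof.* Only the values of $u$ in $B_1$ matter. We may therefore modify $u$ outside $B_1$ so that it is supported in $B_2$ and $\|u\|_{H^3}\lesssim a:=a_r(x)$.

*Step 1: the term $M_\theta u-u$.* Write $S=S_{\theta/2}$, $D=D_{\cos(\theta/2)}$, $M=DS$ and $Y=(1-S)^{1/2}$. Consider the antisymmetric form
$$\omega(w,z)=(\chi w,z)-(w,\chi z).$$
Its terms with three derivatives on both $w$ and $z$ cancel. One integration by parts, together with antisymmetry, gives
$$|\omega(w,z)|\lesssim\min\{\|w\|_{H^2}\|z\|_{H^3},\ \|w\|_{H^3}\|z\|_{H^2}\}.$$
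With $w=\chi(M-1)u$, we have
$$(\chi^2(M-1)u,u)=(w,g)+\omega(w,u).$$

To estimate $(w,g)$, write $w=(M-1)g+(\chi-D\chi)Mu$. The last term has $H^3$ norm $\lesssim\theta^2a$. The operator $D$ is a contraction for $(\cdot,\cdot)$, and $1+S\ge\frac12$ by (12). Hence
$$((M-1)g,g)\le\tfrac12(Sg,Sg)-\tfrac12(g,g)\le-\tfrac14(Yg,Yg).$$

To estimate $\omega(w,u)$, write $w=\chi(D-1)Su-Y^2g$. The first term has $H^2$ norm $\lesssim\theta^2a$, since $1-\cos(\theta/2)\lesssim\theta^2$. The operator $Y$ is symmetric and commutes with $\chi$, so $\omega(Y^2g,u)=\omega(Yg,Yu)$. By (12),
$$\|Yu\|_{H^2}^2\lesssim\theta^2\sum_ll(l+1)\|u_l\|_{H^2}^2=\theta^2\|y\times\nabla u\|_{H^2}^2\lesssim\theta^2a^2 .$$
Also $\|Yg\|^2_{H^3}\lesssim(Yg,Yg)$, because $Yg$ is supported in $B_1$. Altogether,
$$(\chi^2(M-1)u,u)\le-\tfrac14(Yg,Yg)+C\theta a\,(Yg,Yg)^{1/2}+C\theta^2a^2\le-\tfrac18(Yg,Yg)+C\theta^2a^2 .$$

*Step 2: the term $M'_\theta u-u(0)$.* Let $\lambda=\sin(\theta/2)\le2^{-1/2}$ and $\tilde u=u_{x,\lambda r}$. Comparing (14) at the scales $r$ and $\lambda r$ gives
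$$D_\lambda u=\lambda^3\tilde u+D_\lambda\Pi\quad\text{on }B_1,$$
where $\Pi$ is a polynomial of degree at most two with
$$\nabla^2\Pi=r^{-1}(H_{\lambda r}-H_r)(x),\qquad\nabla\Pi(0)=\nabla u(0)-\lambda^2\nabla\tilde u(0).$$
By (6), $|\nabla^2\Pi|\lesssim\bar a_{r,\theta}$. By (15) and the embedding $H^3\subset C^1$, $|\nabla\Pi(0)|\lesssim a+\lambda^2a_{\lambda r}$.

The operator $M'_\theta$ multiplies linear functions by $\lambda^2$. It is $O(\lambda^2)$ on homogeneous quadratic polynomials. Hence
$$\|M'_\theta u-u(0)\|_{H^3(B_1)}\lesssim\lambda^3a_{\lambda r}+\lambda^2(a+\bar a_{r,\theta}).$$
Finally $\lambda a_{\lambda r}\lesssim\bar a_{r,\theta}$, because $a_s\gtrsim a_{\lambda r}$ for $\lambda r\le s\le\sqrt2\lambda r$. The Cauchy–Schwarz inequality completes the proof. $\square$

## 4. Proof of Theorem 1

Since $A\varphi$ is symmetric,
$$\mathcal Q(\mu,f)=\int\langle\eta,A\varphi(\cdot,x)\rangle\,\bar\mu(dx).$$
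Insert (13) and (14). Treat the polynomial by (11) and the remainder by (5). With $k(y)=\chi(y)^2(y\otimes y)^\circ$ and $k_r=k(\cdot/r)$, we obtain
$$\mathcal Q=\frac12\iiint r^{\gamma+3}(\chi^2C_\theta u_{x,r},u_{x,r})\,\beta(d\theta)\frac{dr}r\,\bar\mu(dx)-c_\beta\int_0^\infty r^{\gamma+2}J_r\,\frac{dr}r,$$
where
$$c_\beta=\tfrac3{16}\int\sin^2\theta\,\beta(d\theta),\qquad J_r=\int H_r:(k_r*\eta)\,d\bar\mu .$$

By (1) and the boundedness of $H$, these integrals converge absolutely whenever $\iint_{v\ne w}|v-w|^{\gamma+2}d\bar\mu\,d\bar\mu<\infty$. This holds if $\gamma>-2$. It also holds for all $\gamma>-3$ if $f$ is bounded and $\mu$ has finite support.

Lemma 6 now gives
$$\mathcal Q\le-\tfrac1{16}\mathcal D+C\mathcal R-c_\beta\int_0^\infty r^{\gamma+2}J_r\,\frac{dr}r, \tag{16}$$
where, with $g_{x,r}=\chi u_{x,r}$,
$$\mathcal D=\iint r^{\gamma+3}\,\mathsf d(x,r)\,\frac{dr}r\,\bar\mu(dx),\qquad\mathsf d(x,r)=\int\big((1-S_{\theta/2})g_{x,r},g_{x,r}\big)\,\beta(d\theta)\ge0,$$
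$$\mathcal R=\iint r^{\gamma+3}\theta^2\,\|a_r\|_{L^2(\bar\mu)}\,\|a_r+\bar a_{r,\theta}\|_{L^2(\bar\mu)}\,\beta(d\theta)\frac{dr}r .$$

Now let $\gamma\in(-2,0)$. Pushing both measures forward by $v\mapsto cv$ multiplies $\mathcal Q$, $\varepsilon^2$ and $\|f\|_{L^3}$ by $c^{3+\gamma}$, $c^3$ and $c^{-2}$ respectively. So it suffices to prove (2) when $\|f\|_{L^3}=1$. In that case, (7) and the bound $a_r\le r^{-3/2}\varepsilon$ give
$$\|a_r\|_{L^2(\bar\mu)}\lesssim\varepsilon\min(r^{-1/2},r^{-3/2}).$$
By Minkowski's inequality, $\|\bar a_{r,\theta}\|_{L^2(\bar\mu)}\lesssim\varepsilon r^{-1/2}$ for $r\le1$. For $r\ge1$,
$$\|\bar a_{r,\theta}\|_{L^2(\bar\mu)}\lesssim\varepsilon r^{-1}\min\big(1,(\theta r)^{-1/2}\big)\le\varepsilon r^{-1}(\theta r)^{p-2}.$$
Therefore, by (A),
$$\mathcal R\lesssim\varepsilon^2\int_0^1r^{\gamma+2}\frac{dr}r+\varepsilon^2\int_1^\infty\big(r^\gamma+r^{\gamma+p-3/2}\big)\frac{dr}r\lesssim\varepsilon^2. \tag{17}$$

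By (5), $|k_r*\eta|\lesssim a_r$. So (6) and (7) give
$$|J_r|\lesssim\varepsilon^2\min(1,r^{-2}). \tag{18}$$
Since $-2<\gamma<0$, the last integral in (16) is $O(\varepsilon^2)$. This proves (2).

For two weak solutions, put $\eta_t=g_t-f_t$. By (4),
$$\|\eta_t\|^2-\|\eta_s\|^2=\langle\eta_t-\eta_s,\Gamma*(\eta_t+\eta_s)\rangle. \tag{19}$$
The Hessian of $\Gamma*\eta_t$ is bounded and jointly continuous in time and space. The weak formulation and (1) therefore give $\frac d{dt}\|\eta_t\|^2=2\mathcal Q(g_t,f_t)$. Gronwall's lemma completes the proof. $\square$

## 5. Proof of Theorem 2

For $V\in\mathbb R^{3N}$, let $\mu_V$ be its empirical measure and $\bar V=N^{-1}\sum_iV_i$ its mean. Put
$$\tilde f_t=f_t(\cdot-\bar V),\qquad G(t,V)=\|\mu_V-\tilde f_t\|^2 .$$
Collisions preserve $\bar V$, and the equation is translation invariant. By (4) and (19), $G$ is symmetric, $C^1$ in $t$ and $C^2$ in $V$. Write $G_t=G(t,V(t))$. We have
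$$\|\mu^N_t-f_t\|_{H^{-3}}\le G_t^{1/2}+C|\bar V|,\qquad\mathbb E|\bar V|^2\lesssim N^{-1}. \tag{20}$$
So it suffices to estimate $G_t$. The first two steps below also apply in the setting of Theorem 3.

*Initial error.* The distributions $\zeta_i=\delta_{V_i(0)}-f_0+V_i(0)\cdot\nabla f_0$ are independent and centred. With $v=V_i(0)$,
$$\hat\zeta_i(\xi)=(e^{-\mathrm i\xi\cdot v}-1+\mathrm i\xi\cdot v)+(1-\hat f_0(\xi))(1-\mathrm i\xi\cdot v).$$
By scaling, the first bracket has squared norm $C|v|^3$. Also $|1-\hat f_0(\xi)|\lesssim\min(1,|\xi|^2)$. Thus $\|\zeta_i\|^2\lesssim1+|v|^3$.

The same scaling shows that the difference between $\mu^N_0-\tilde f_0$ and $N^{-1}\sum_i\zeta_i$ has squared norm $\lesssim|\bar V|^3$. By the Marcinkiewicz–Zygmund inequality, $\mathbb E|\bar V|^3\lesssim N^{-3/2}$. Hence
$$\mathbb EG_0\lesssim N^{-1}. \tag{21}$$

*Local error.* The four velocities in a collision form a rectangle with diagonal $|v-w|$. Since the squared norm is the energy for the kernel $\Gamma$,
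$$\|\delta_{v'}+\delta_{w'}-\delta_v-\delta_w\|^2=\frac{|v-w|^3}{24\pi}\Big(1-\cos^3\tfrac\theta2-\sin^3\tfrac\theta2\Big)\lesssim\theta^2|v-w|^3 .$$
Expanding the square in $\mathcal LG$ gives
$$(\partial_t+\mathcal L)G=2\mathcal Q(\mu_V,\tilde f_t)+\mathcal E(V),\qquad0\le\mathcal E(V)\lesssim\frac1N\big\langle\mu_V\otimes\mu_V,|v-w|^{\gamma+3}\big\rangle. \tag{22}$$

*The integrating factor.* Let $\gamma\in(-2,0)$. Conditionally on $V(0)$, the process stays in a compact set, on which $G$, $\partial_tG$ and $\mathcal LG$ are bounded. So Dynkin's formula applies.

By (1), $|\mathcal L\langle\mu_V,|v|^3\rangle|\lesssim1+\langle\mu_V,|v|^3\rangle$. Gronwall's lemma bounds the expected third moment on $[0,T]$, uniformly in $N$. Hence $\mathbb E\int_0^T\mathcal E(V(t))\,dt\le C/N$.

Let $\Theta_t=2C\int_0^t\|f_s\|_{L^3}^{|\gamma|/2}ds$, with $C$ from (2). By (2) and (22),
$$(\partial_t+\mathcal L)(e^{-\Theta_t}G)\le\mathcal E\quad\text{for a.e. }t.$$
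Thus, for every stopping time $\tau\le T$,
$$\mathbb EG_\tau\le e^{\Theta_T}\Big(\mathbb EG_0+\mathbb E\int_0^T\mathcal E(V(t))\,dt\Big)\le\frac CN .$$
Deterministic $\tau$ gives the first claim. Taking for $\tau$ a first passage time gives $\mathbb P(\sup_{t\le T}G_t>a^2)\le C/(Na^2)$. Integrating the minimum of this bound and $1$ over $a>0$ gives the second claim. $\square$

## 6. Proof of Theorem 3

For $\gamma\le-2$, the bound (18) no longer controls small $r$. We gain one factor of $r$ by integrating by parts, using the Fisher information. The resulting terms are absorbed by the dissipation $\mathcal D$.

In Sections 6.1 and 6.2, $\mu$ has finite support, $f$ satisfies (3), and both have mean zero. Put
$$h=\sup_x\frac{|H(x)|}{\langle x\rangle}.$$
By (6), $|H|\lesssim\int_0^\infty a_s\,ds$. Using (8) and $a_s\lesssim\min(1,s^{-3/2}\varepsilon)$, we have
$$\|\langle x\rangle a_r\|_{L^2(\bar\mu)}\lesssim\varepsilon,\qquad\|H\|_{L^2(\bar\mu)}\lesssim\varepsilon,\qquad h\le\|H\|_{L^\infty}\lesssim1+\varepsilon. \tag{23}$$

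### 6.1 The dissipation controls the Hessian

**Lemma 7.** $h^2\lesssim\varepsilon^2+\mathcal D$.

*Proof.* Let $w=\sum_mw_m(|y|)Y_{lm}(y/|y|)$ be a compactly supported $H^1$ function of a single degree $l$, where the $Y_{lm}$ are real orthonormal spherical harmonics. For $|y|\ge\frac12$, the addition theorem gives
$$|w(y)|^2\lesssim(2l+1)\sum_mw_m(|y|)^2\lesssim(2l+1)\sum_m\int_0^\infty|w_mw_m'|\,s\,ds .$$
Hence
$$|w(y)|^2\lesssim\sum_m\int_0^\infty\big(s^2w_m'^2+(2l+1)^2w_m^2\big)ds\lesssim\|\nabla w\|_{L^2}^2 .$$
For $l=0$ the last step is Hardy's inequality. The constants do not depend on $l$.

Let $g=g_{x,r}$. A second derivative of $g_l$ has components only in the degrees $l-2$, $l$ and $l+2$. So $|\nabla^2g_l(y)|^2\lesssim(g_l,g_l)$ for $|y|\ge\frac12$. By (12) and the lower bound on $\beta$,
$$\mathsf d(x,r)\gtrsim\sum_ll^\nu(g_l,g_l).$$
Since $\nu>1$, summing over $l$ with the Cauchy–Schwarz inequality gives
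$$|\nabla^2g(y)|^2\lesssim a_r(x)^2+\mathsf d(x,r)\qquad(|y|\ge\tfrac12).$$

Fix $z\in\mathbb R^3$. By (3), there are $\rho_0,R_0>0$, depending only on $K$, such that
$$E_z=\{x:|x|\le R_0,\ |x-z|\ge\rho_0\}$$
has $f$-mass at least $\frac12$. Let $x\in E_z$ and $\frac43|z-x|\le r\le2|z-x|$. Then $1\lesssim r\lesssim\langle z\rangle$, and $\chi$ is a positive constant near $y=(z-x)/r$.

By (14), $H(z)=H_r(x)+r\nabla^2u_{x,r}(y)$. Therefore
$$|H(z)|^2\lesssim\varepsilon^2/r+r^2\mathsf d(x,r)\lesssim\varepsilon^2+\langle z\rangle^2r^{\gamma+3}\mathsf d(x,r).$$
Integrate over these $x$ and $r$ against $f(dx)\,dr/r$, and use $f\le\bar\mu$. $\square$

### 6.2 Isolating the close pairs

Let $q(y)=-y\int_{|y|}^\infty s\chi(s)^2ds$, where $\chi(s)$ denotes the radial profile of $\chi$. The vector field $q$ is smooth, odd and supported in $B_1$, and $(\nabla q)^\circ=k$. With $q_r=q(\cdot/r)$, we have $k_r=r(\nabla q_r)^\circ$. By (5), $|q_r*\eta|\lesssim a_r$.

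For $r_0\in(0,1]$, define
$$\mathbf k=\int_0^{r_0}r^{\gamma+2}k_r\frac{dr}r,\qquad\mathbf q=\int_0^{r_0}r^{\gamma+3}q_r\frac{dr}r,\qquad W=\mathbf q*\eta,\qquad Z=\int H:(\mathbf k*\eta)\,d\mu .$$
The field $\mathbf q$ is bounded and continuous. Both $\mathbf q$ and $\mathbf k$ vanish at $0$. Away from $0$,
$$\mathbf k=(\nabla\mathbf q)^\circ,\qquad|\nabla\mathbf q(y)|\lesssim|y|^{-1}1_{|y|\le1}.$$
By (23) and $\gamma>-3$,
$$\|\langle x\rangle W\|_{L^2(\mu)}\lesssim r_0^{\gamma+3}\varepsilon. \tag{24}$$

**Lemma 8.** *There are $c,C>0$, depending only on $\gamma,\beta,K$, such that*
$$\mathcal Q(\mu,f)\le-ch^2+C\varepsilon^2+Cr_0^{\gamma-3/2}\varepsilon^3-c_\beta Z .$$

*Proof.* We start from (16). By (23), the part $r\le1$ of $\mathcal R$ is $\lesssim\varepsilon^2\int_0^1r^{\gamma+3}dr/r\lesssim\varepsilon^2$. The range $r\ge1$ contributes $O(\varepsilon^2)$ to $\mathcal R$ and to the integral of $J_r$, exactly as in (17) and (18).

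For $r\le1$, let $J_r^f=\int fH_r:(k_r*\eta)\,dx$. Integrate by parts, and use $|\nabla H_r|\lesssim a_r$ and $|H_r|\lesssim h\langle x\rangle$:
$$|J^f_r|=r\Big|\int(q_r*\eta)\cdot\operatorname{div}(fH_r^\circ)\Big|\lesssim r\int a_r^2f+rh\,I(f)^{1/2}\|\langle x\rangle a_r\|_{L^2(f)}\lesssim r\varepsilon(\varepsilon+h).$$

For $r_0<r\le1$, write
$$J_r=2J_r^f+\langle\eta,H_r:(k_r*\eta)\rangle .$$
By (5), $\|\nabla^n(k_r*\eta)\|_{L^2}\lesssim r^{-n}\varepsilon$ for $n\le3$. By (4), (6) and Leibniz's rule, the last pairing is $O(r^{-7/2}\varepsilon^3)$.

For $r\le r_0$, write
$$J_r=J_r^f+\int(H_r-H):(k_r*\eta)\,d\mu+\int H:(k_r*\eta)\,d\mu .$$
The middle term is $O(r\varepsilon^2)$, by $|H_r-H|\lesssim\int_0^ra_s\,ds$ and (23).

Integrating over all three ranges gives
$$\int_0^\infty r^{\gamma+2}J_r\frac{dr}r=Z+O\big(\varepsilon^2+\varepsilon h+r_0^{\gamma-3/2}\varepsilon^3\big).$$
Lemma 7 and Young's inequality complete the proof. $\square$

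### 6.3 Integration by parts in the particle variables

Choose
$$r_0=N^{-1/9},\qquad L=r_0^{3-2\gamma},\qquad\Psi(s)=\frac{Ls}{L+s}\quad(s\ge0).$$
Then $Lr_0^{2\gamma+6}=N^{-1}$ and $NL=N^\kappa$. The function $\Psi$ is increasing and concave, and
$$\Psi'\le1,\qquad s\Psi'\le\Psi\le L,\qquad s|\Psi''|\le2\Psi',\qquad r_0^{\gamma-3/2}s^{3/2}\Psi'\le\Psi. \tag{25}$$

Fix $t$. Apply the preceding estimates to $\mu=\mu_V$ and $\tilde f_t$, with all weights centred at $\bar V$. Then $\varepsilon^2=G(t,V)$. Below, $\Psi$ and its derivatives are evaluated at $G$, and $V$ has law $F_t$.

**Lemma 9.** $\ |\mathbb E[\Psi'Z]|\lesssim N^{-1/2}\,\mathbb E[\Psi'h^2]^{1/2}+\mathbb E\Psi+N^{-1}$.

*Proof.* The velocities are almost surely distinct. Put $\Xi_i(V)=H(V_i)^\circ\,W(V_i)$. Let $\nabla_i$ denote the full derivative in $V_i$, including the dependence through $\mu_V$ and $\bar V$. The self-interaction terms in $H(V_i)$ and $W(V_i)$ vanish identically. Hence
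$$\nabla_i[H(V_i)]=\frac1N\sum_{j\ne i}\nabla^3\Gamma(V_i-V_j)-\Big(1-\frac1N\Big)(\nabla^3\Gamma*\tilde f_t)(V_i),$$
$$(\nabla_i[W(V_i)])^\circ=(\mathbf k*\eta)(V_i)+\frac1N(\mathbf k*\tilde f_t)(V_i)=(\mathbf k*\eta)(V_i)+O(N^{-1}).$$

The function $U-N^{-1}\nabla^3\Gamma(\cdot-V_i)$ is continuous at $V_i$, and $\nabla^3\Gamma$ is bounded. Thus
$$|\nabla_i[H(V_i)]|\lesssim\liminf_{r\to0}a_r(V_i)+N^{-1}.$$
By (23), (24) and Fatou's lemma,
$$\frac1N\sum_i\operatorname{div}_i\Xi_i=Z+O(G+N^{-1}). \tag{26}$$
Differentiating $G$ and using (23) also gives
$$\nabla_iG=\frac2N\big(\nabla\varphi(V_i)-\langle\tilde f_t,\nabla\varphi\rangle\big),\qquad|\nabla_iG|\lesssim\frac{1+\varepsilon}N\langle V_i-\bar V\rangle. \tag{27}$$

The field $\Psi'\Xi_i$ is bounded, and it is $C^1$ off the diagonals. Hardy's inequality gives
$$\mathbb E|V_i-V_j|^{-2}\le I(F_t)<\infty. \tag{28}$$
So its divergence is integrable, and a cutoff at distance $\rho$ from the diagonals produces an error $O_N(\rho)$. After also cutting off at infinity and passing to the limit, we may integrate by parts:
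$$\mathbb E\Big[\frac{\Psi'}N\sum_i\operatorname{div}_i\Xi_i\Big]=-\mathbb E\Big[\frac{\Psi'}N\sum_i\Xi_i\cdot\nabla_i\log F_t\Big]-\mathbb E\Big[\frac{\Psi''}N\sum_i\Xi_i\cdot\nabla_iG\Big].$$

By (24), $N^{-1}\sum_i|\Xi_i|^2\lesssim r_0^{2\gamma+6}Gh^2$. Since $I(F_t)\le KN$, the first term on the right is at most a constant times
$$r_0^{\gamma+3}\,\mathbb E[\Psi'^2Gh^2]^{1/2}\le r_0^{\gamma+3}L^{1/2}\,\mathbb E[\Psi'h^2]^{1/2}=N^{-1/2}\,\mathbb E[\Psi'h^2]^{1/2}.$$
By (27) and (23)–(25), the integrand in the second term is at most a constant times
$$|\Psi''|\,\frac{1+\varepsilon}N\,\|H\|_{L^2(\mu)}\|\langle x-\bar V\rangle W\|_{L^2(\mu)}\lesssim\Psi'\,\frac{1+\varepsilon}N\lesssim\Psi+\frac1N .$$
Combining these two bounds with (26) proves the lemma. $\square$

### 6.4 Conclusion

By concavity, $(\partial_t+\mathcal L)\Psi(G)\le\Psi'(G)(\partial_t+\mathcal L)G$. So (22), Lemma 8 and (25) give
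$$(\partial_t+\mathcal L)\Psi(G)\le-2c\,\Psi'h^2+C\Psi+\mathcal E-2c_\beta\Psi'Z. \tag{29}$$

We check that expectations may be taken. The functions $\Psi(G)$, $\partial_t\Psi(G)$ and $\Psi'h^2$ are bounded, by (23) and (25). From (27) and $|\nabla^2G|\le C_N(1+|V|)$, we get $|\nabla^2\Psi(G)|\le C_N(1+|V|^2)$. Then (1), (28), conservation of energy and the fourth moment of $f_0$ give
$$\mathbb E\int_0^T|\mathcal L\Psi(G)|\,dt<\infty .$$
The local martingale in Dynkin's formula for $\Psi(G_t)$ is therefore dominated by an integrable random variable, and so it is a martingale.

Since $0<\gamma+3\le1$, conservation of energy gives $\mathbb E\mathcal E\lesssim N^{-1}$. Take expectations in (29), apply Lemma 9, and absorb $\mathbb E[\Psi'h^2]$ by Young's inequality. This yields
$$\mathbb E\Psi(G_t)\le\mathbb EG_0+C\int_0^t\big(\mathbb E\Psi(G_s)+N^{-1}\big)\,ds .$$
By (21) and Gronwall's lemma, $\mathbb E\Psi(G_t)\le C/N$ for $t\le T$. Since $\Psi(s)\ge\frac12\min(s,L)$ and $NL=N^\kappa$,
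$$\mathbb E\min(NG_t,N^\kappa)\le C .$$
Together with (20), this is the main assertion. The tail bound follows from Markov's inequality. The mean-square bound follows because probability measures are uniformly bounded in $H^{-3}$. $\square$
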